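\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[Spectra of magnetic $Sol$-manifolds]
{Spectra of magnetic $Sol$-manifolds: \\ transcendence and Poisson statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The level spacings of the Laplacian with an invariant magnetic potential on a
compact $Sol$-manifold are studied. These integrable operators depend on finitely
many parameters. It is proved that, once the arithmetic multiplicities are
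discarded, consecutive spacings are asymptotically independent and exponentially
distributed, as predicted by Berry and Tabor. The convergence is in measure with
respect to the parameters. The field may be so weak that it moves the levels by an
arbitrarily slowly growing number of mean spacings. The result is derived from a
rigidity theorem for point processes invariant under shears along a transcendental curve.
\end{abstract}

\maketitle

\section{Introduction}

In 1977 Berry and Tabor \cite{BeT} predicted that the high energy levels of a
typical integrable quantum system look like the points of a Poisson process.
In particular, the spacings between neighbouring levels should be independent and
exponentially distributed.

Sinai \cite{Si} and Major \cite{Maj} proved Poisson laws in a lattice point model
with a random non-smooth boundary, that is, with infinitely many parameters. For
operators on a compact manifold with finitely many parameters, the published
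results known to us concern correlations of bounded order. They include the
theorems on flat tori and boxes of Sarnak \cite{Sa}, Eskin, Margulis and Mozes
\cite{EMM}, Marklof \cite{Mar}, VanderKam \cite{VK} and Kim, Marklof and Welsh
\cite{KMW}; see \cite{LRT} for the related sequences $\alpha n^d \bmod 1$. The
spacing distribution involves the correlations of all orders at once. A recent
account of the problem is given in \cite{KMW}.

The $Sol$-manifolds are a demanding test of the prediction. Their geodesic flows
are integrable but have positive topological entropy \cite{BT}. Bolsinov, Dullin
and Veselov \cite{BDV} computed their spectra and found that the multiplicities
are governed by an indefinite binary quadratic form. As a consequence almost all
spacings are zero, whatever the parameters of the metric. This leaves the question
of how the {\it distinct} eigenvalues are distributed.

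In this paper we answer the question in the presence of an invariant magnetic
potential, which breaks the time reversal symmetry but keeps both the
integrability and the arithmetic degeneracy. We show that the distinct eigenvalues
obey the full Poisson law, in measure over the five parameters of the operator
(Theorem \ref{main}). The field can be extremely weak. The case when it is exactly
zero is not covered.

No correlation beyond the second is computed. Changing the parameters on the scale
of the mean spacing {\it shears} the local picture of the spectrum, so every limit
of this picture is a stationary process of hyperplanes in the parameter space.
Davidson asked whether a stationary line process without parallel lines must be a
mixture of Poisson processes. This is so under regularity assumptions on the
conditional intensity \cite{Pap, Kal1}, which seem impossible to check for spectra,
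and Kallenberg \cite{Kal2} built a counterexample from a random lattice. We prove
that no regularity is needed when the normals of the hyperplanes lie on a
sufficiently transcendental curve in $\R^4$ (Theorem \ref{rigid}). For
$Sol$-manifolds this condition comes down to the algebraic independence of the
complete elliptic integrals.

We should mention the sources of the main ideas. We follow pairs of nearby orbits
as Ratner did for horocycle flows \cite{Ra}, and bound a slow entropy in the sense
of \cite{KT}. The compactness behind this bound was suggested by the rank estimates
for design matrices \cite{BDWY}. The opposite bound uses osculating polynomials, in
the spirit of Bombieri and Pila \cite{BP}.

The paper is organised as follows. In section 2 we describe the spectrum and state
the main result. The rigidity theorem is stated in section 3 and proved in
sections 4--6; these four sections do not involve $Sol$-manifolds and have their
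own notation. In section 7 we return to the spectrum.

\section{$Sol$-manifolds and their magnetic Laplacians}

Let $A\in SL(2,\mathbb Z)$ have eigenvalues $e^{\pm\mu}$, $\mu>0$, and let $(u,v)$
be linear coordinates on the torus $T^2$ along its eigenvectors. The manifold
$M^3_A$ is the quotient of $T^2\times\R$ by
$(u,v,z)\mapsto(e^{\mu}u,e^{-\mu}v,z+1)$. The invariant vector fields
$D_u=e^{\mu z}\partial_u$ and $D_v=e^{-\mu z}\partial_v$ descend to $M_A^3$, and
the Laplacians of the $Sol$-metrics are
$$
\Delta=ED_u^2+2FD_uD_v+GD_v^2+\partial_z^2,\qquad E>0,\quad EG>F^2 .
$$
An invariant magnetic potential along the fibres (cf.\ \cite{He}) gives, up to an
additive constant, the self-adjoint operator
\begin{equation}\label{H}
H=-\Delta-ia\,(b_1D_u+b_2D_v).
\end{equation}
The real numbers $E,F,G,b_1,b_2$ are our {\it parameters}. The coupling constant
$a$ may be taken equal to 1.

Expand in Fourier series along the fibres. As in \cite[section 5]{BDV}, the zero
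mode gives the eigenvalues $4\pi^2k^2$, and each $A^*$-orbit of non-zero modes
$e^{i(p_uu+p_vv)}$ gives an operator on $L^2(\R)$. We have $p_up_v=c_0n$, where
$c_0>0$ is a constant and $n$ is the value at this mode of a primitive indefinite
integer form $Q$ of non-square discriminant. Put
$$
c=2c_0\sqrt{EG},\quad \beta=2c_0F=c\cos\theta,\quad
\beta_1=b_1\sqrt{c/2E},\quad \beta_2=b_2\sqrt{c/2G},
$$
with $0<\theta<\pi$, and let $\epsilon=\sgn p_u$. After a shift of $z$ the
operator becomes
\begin{equation}\label{ode}
-\frac{d^2}{dz^2}+c|n|\cosh2\mu z+\beta n
+\epsilon a\sqrt{|n|}\,\bigl(\beta_1e^{\mu z}+\sgn(n)\beta_2e^{-\mu z}\bigr).
\end{equation}
It depends on the mode only through $n$ and $\epsilon$, which is the source of the
multiplicities. We call its eigenvalues $\cE_{n,\epsilon,k}$, $k\ge1$, the
{\it levels}. Here $n\ne0$ runs over the integers represented by $Q$ and
$\epsilon=\pm1$.

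By a theorem of Bernays \cite{Be}, applied to $\pm Q$, there are $\kappa_\pm>0$
such that
\begin{equation}\label{bern}
\#\{n:\ 0<\pm n\le x,\ n\text{ is represented by }Q\}\sim\kappa_\pm\,x/\sqrt{\log x}.
\end{equation}
We shall see that the number of levels up to $\Lambda$ is asymptotic to
\begin{equation}\label{weyl}
\bar N(\Lambda)=\frac{4\bigl(\kappa_+\theta+\kappa_-(\pi-\theta)\bigr)}
{3\pi\mu c\sin\theta}\,\frac{\Lambda^{3/2}}{\sqrt{\log\Lambda}} .
\end{equation}
Let $\cE_1<\cE_2<\dots$ be the distinct eigenvalues of $H$ greater than 2, and let
$\delta_j=\bar N(\cE_{j+1})-\bar N(\cE_j)$ be the unfolded spacings.

\begin{theorem}\label{main}
Let $a=1$. For every $r\ge1$ and $s_1,\dots,s_r\in(0,\infty]$, as $\Lambda\to\infty$,
$$
\frac{1}{\bar N(\Lambda)}\,
\#\{j:\ \cE_j\le\Lambda,\ \delta_{j}\le s_1,\dots,\delta_{j+r-1}\le s_r\}
\longrightarrow\prod_{i=1}^r(1-e^{-s_i})
$$
in Lebesgue measure on every compact set of parameters. The same holds if
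$a=a(\Lambda)\in(0,1]$ and $a\Lambda/\sqrt{\log\Lambda}\to\infty$.
\end{theorem}

{\bf Remark.} The magnetic term moves the levels below $\Lambda$ by
$O(a\sqrt\Lambda)$, which is $O(a\Lambda/\sqrt{\log\Lambda})$ mean spacings. The
theorem allows this number to grow arbitrarily slowly.

\section{Shear-invariant point processes}

Let $\Omega\subset\R$ be a finite union of disjoint compact intervals, and let
$$
w=(1,w_1,w_2,w_3):\Omega\to\R^4
$$
be an injective real-analytic map with $w'\ne0$. We assume that on each of the
intervals {\it the functions $w_1,w_2,w_3$ are algebraically independent over
$\R$}. The group $V=\R^4$ acts on $\Omega\times\R$ by the shears
$(\om,s)\mapsto(\om,s+t\cdot w(\om))$. The sets $\{\om\}\times\R$ are called
{\it fibres}, and $|\cdot|$ of a set is its Lebesgue measure.

\begin{theorem}\label{rigid}
Let $\xi$ be a point process on $\Omega\times\R$ with shear-invariant law. Suppose
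that for every rectangle $W$
\begin{equation}\label{mom}
\EE\,\xi(W)=|W|,\qquad \operatorname{Var}\xi(W)\le|W|.
\end{equation}
Then $\xi$ is a Poisson process.
\end{theorem}

The proof is by contradiction. From a counterexample we construct an extremal one
with a Lie group of symmetries (section 4). To it we attach an integer $d$, and show
that $R^{d+1/4}$ patterns suffice to describe it in a ball of radius $R$ (section 5).
Using the symmetries we then show that they do not suffice (section 6).

We begin with second moments. A {\it system} is a measure-preserving action $T_t$
of $V$ on a standard probability space $Y$. We put $e=(1,0,0,0)$ and
$T_\sigma=T_{\sigma e}$ for $\sigma\in\R$. Suppose that a measurable
$V$-invariant family of countable sets $\mathsf D(y)\subset\Omega$ is given, which
almost surely avoids any fixed null set. Below it will consist of the fibres
charged by countably many random measures, and is enlarged when needed. Define a
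measure $m$ on the pairs $(y,\om)$, $\om\in\mathsf D(y)$, by
$$
\int g\,dm=\EE\sum_\om g(y,\om).
$$
It disintegrates as $m=\int m_\om\,d\om$ with $V$-invariant $m_\om$. The norms of
$L^2(m)$ and $L^2(m_\om)$ are denoted by $\|\cdot\|$ and $\|\cdot\|_\om$.

We call $g$ a {\it ridge function} if $g(T_vy,\om)=g(y,\om)$ for $v\perp w(\om)$.
Its {\it profiles} are the functions $\sigma\mapsto g(T_\sigma y,\om)$. It is
{\it admissible} if $|g|$, the $L^1$ norms of the profiles and $\int|g|\,dm_\om$
are all uniformly bounded.

\begin{lemma}\label{det}
Suppose that the positive measures $a_n(\om,\sigma)\rho_n(d\om)d\sigma$ converge
vaguely to $a(\om,\sigma)d\om\,d\sigma$. Put
$G_n(t,d\om)=a_n(\om,t\cdot w(\om))\rho_n(d\om)$ and define $G$ similarly. Then
$G_n\,dt\to G\,dt$ vaguely. For two such sequences,
$G_n\otimes G_n'\,dt\to G\otimes G'\,dt$ vaguely on $V\times\{\om\ne\om'\}$.
\end{lemma}

{\it Proof.} For $\om\ne\om'$ the map $t\mapsto(t\cdot w(\om),t\cdot w(\om'))$ has
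rank 2. Integrating a test function over its level sets gives a continuous
compactly supported function of $(\om,\sigma,\om',\sigma')$, which is tested against
the product of the given measures. The first claim is proved in the same way. \qed

\begin{lemma}\label{pair}
In an ergodic system, any two integrable ridge functions satisfy
\begin{equation}\label{pf}
\EE\sum_{\om\ne\om'}g(y,\om)g'(y,\om')=\int g\,dm\int g'\,dm .
\end{equation}
Hence $\Sigma g=\sum_\om g(y,\om)-\int g\,dm$ defines an isometry from the ridge
functions in $L^2(m)$ to $L^2(Y)$. An equivariant random measure on
$\Omega\times\R$ with intensity at most Lebesgue which charges no fibre is
non-random.
\end{lemma}

{\it Proof.} Let $g,g'\ge0$. For an interval $\theta$, the averages
$R^{-1}\sum_{\om\in\theta}\int_0^Rg(T_{\pm\sigma}y,\om)d\sigma$ converge almost
surely. A shear moves all the profiles by a bounded amount, so the limit is
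$V$-invariant and therefore constant. Apply Lemma \ref{det} to
$a_n=g(T_{n\sigma}y,\om)$ with counting measures $\rho_n$. The ergodic theorem for
$V$ gives (\ref{pf}) with a cut-off away from the diagonal, which is removed by
monotone convergence. The same argument applies to a random measure convolved in
$s$ with a bump function. If it charges no fibre, there is no diagonal term and
all variances vanish. \qed

\section{Extremal processes and their symmetries}

\begin{prop}\label{model}
If Theorem \ref{rigid} is false, there are an ergodic system $Y$, a connected Lie
group $\cG$ acting on $Y$ and preserving the measure, and a non-zero ridge function
$h$ with values in $[0,1]^r$, with the following properties.
\begin{enumerate}
\item[(a)] The group $V$ acts through a homomorphism to the centre of $\cG$. The
function $h$ is smooth along the $\cG$-orbits, and it and all its derivatives are
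admissible.
\item[(b)] For almost every $\om$ the space $\fn_\om=\{X:\|Xh\|_\om=0\}$ is an
ideal of the Lie algebra $\fg$ of $\cG$. No $X\neq0$ lies in almost all $\fn_\om$.
\item[(c)] Let $h,h'$ be the two copies of $h$ in an ergodic self-joining of $Y$.
If $\|h'-h\|$ is small enough, then $h'=h\circ\exp X$ for some $X\in\fg$ with
$|X|\le C\|h'-h\|$.
\end{enumerate}
\end{prop}

To prove this we set up a variational problem. Let $\mathcal K$ be the set of laws
of shear-invariant random measures $\zeta$ which satisfy (\ref{mom}) and give mass
at most 1 to every fibre. The law of $\xi$ is in $\mathcal K$, because
$\EE\,\xi(W)(\xi(W)-1)\le|W|^2$. Given the bound on the fibres, (\ref{mom}) holds if
and only if almost every ergodic component has Lebesgue intensity: use long
rectangles in one direction and Lemma \ref{pair} in the other. So $\mathcal K$
contains the ergodic components of its members, and also the half-sum of two members
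defined on a common ergodic system.

If $\xi$ is not Poisson, there is a continuous compactly supported $f$ with
$0\le f\le\frac12$ and $\EE\prod_{x\in\xi}(1-f(x))\ne e^{-\int f}$. After a small
perturbation, $f$ vanishes identically on no fibre. Write
$\zeta=\zeta^a+\zeta^c$, where $\zeta^a$ is the part carried by fibres of positive
mass, and put
$$
h(\om)=\int_{\{\om\}\times\R}f\,d\zeta,\qquad
\Phi=e^{-\zeta^c(f)}\prod_\om(1-h(\om)),
$$
$$
J=\pm\bigl(\EE\,\Phi-e^{-\int f}\bigr)-\gamma\|h\|^2
-\gamma\,\EE\,\zeta^a(\Omega\times[0,1]).
$$
The function $h$ is an admissible ridge function. Choose the sign and a small
$\gamma>0$ so that $J(\xi)>0$.

\begin{lemma}
The maximum of $J$ on $\mathcal K$ is attained at an ergodic law with $h\ne0$.
\end{lemma}

{\it Proof.} A maximising sequence is tight, so we may assume that
$\zeta_n\to\zeta$ almost surely. The limit is invariant and satisfies (\ref{mom}).
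For a continuous compactly supported $0\le\varphi\le1$, let $\rho_n,\rho$ be the
projections of $\varphi\zeta_n,\varphi\zeta$ to $\Omega$. By Lemma \ref{pair},
$$
\EE\,(\rho_n\otimes\rho_n)\{0<|\om-\om'|\le\beta\}\le C\beta .
$$
Thus an atom of $\rho$ cannot arise by merging: in probability, it is the limit in
position and mass of single atoms of $\rho_n$. It follows that the fibres of $\zeta$
have mass at most 1, that $\Phi$ converges, and that both penalties are lower
semicontinuous. So the maximum is attained. As $J$ is affine in the law, it is
attained at an ergodic law. If $h=0$ there, then $\Phi=e^{-\int f}$ by Lemma
\ref{pair}, and $J\le0$. \qed

Fix such a law. A {\it copy} in an ergodic system $Y$ is the function $h$ of an
equivariant random measure on $Y$ having this law. It determines the measure,
because convolution with a non-zero compactly supported function is injective on
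finite measures. Since $\Sigma$ is an isometry, the copies form a complete separable
metric space, and we may assume that they all live on one $\mathsf D$.

\begin{lemma}\label{lc}
In an ergodic system every copy $h$ has a compact neighbourhood in the space of
copies.
\end{lemma}

{\it Proof.} Let $\Phi^\om$ and $\Phi^{\om\om'}$ be $\Phi$ with one or two factors
omitted. Let $\psi$ be the conditional expectation of $\Phi^\om-\EE\Phi$, under $m$,
on the ridge functions. For a ridge function $g$ we have
$|\int g\,(\Phi-\EE\Phi)dm|=|\EE(\Phi\,\Sigma g)|\le\|g\|$. As
$\Phi^\om=\Phi/(1-h)$, this shows that $\psi\in L^2(m)$.

Remove a small proportion of $\zeta^a$ on an equivariant set, and replace the
removed measure by its expectation. The law stays in $\mathcal K$, so $J$ cannot
increase. The first variation gives
$$
\int f(\om,s+\sigma)\,|\psi(T_\sigma y,\om)|\,d\sigma\ge\gamma
\quad\text{for $\zeta^a$-almost every }(\om,s).
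$$
If $f$ is supported in $|s|\le M$, it follows that
\begin{equation}\label{supp}
\Psi:=\int_{-2M}^{2M}|\psi\circ T_\sigma|\,d\sigma\ge\gamma\quad\text{on }\{h\ne0\}.
\end{equation}
In particular $m\{h\ne0\}<\infty$. By (\ref{pf}), the number of $\om$ with
$h(y,\om)\neq0$ has a finite second moment, and its law is the same for all copies.

Let $h_n\to h$ be copies. Their supports have bounded measure, so $h_n\to h$ in
$L^1(m)$. Hence $\Phi_n^\om-\Phi^\om$ and $\Phi_n^{\om\om'}-\Phi^{\om\om'}$ tend to
zero in probability, uniformly in $\om,\om'$. By uniform integrability
$\int_{h_n\ne0}|\Psi_n-\Psi|\,dm\to0$. So by (\ref{supp}) the support of $h_n$ lies,
up to measure $o(1)$, in the fixed set $U=\{\Psi\ge\gamma/2\}$, which has finite
measure.

If the lemma fails, there are copies $h_n'\ne h_n''$, both tending to $h$, such that
$u_n=(h_n'-h_n'')/\|h_n'-h_n''\|$ tends weakly to zero. The half-sum of the two
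measures does not have a larger $J$. Differentiating $\Phi$ twice along the segment
between them, we obtain
$$
\frac\gamma4\le\frac18\,\sup\Bigl|\,\EE\sum_{\om\ne\om'}
u_n(\om)u_n(\om')\,\tilde\Phi^{\om\om'}\Bigr|,
$$
where $\tilde\Phi$ runs along the segment. By the Cauchy--Schwarz inequality,
(\ref{pf}) and uniform integrability, replacing $\tilde\Phi$ by $\Phi$ costs $o(1)$.
By (\ref{pf}) the resulting bilinear form is bounded on $L^1\times L^1$. It therefore
has a bounded kernel, and is Hilbert--Schmidt on $L^2(U)$. The part of $u_n$ outside
$U$ tends to zero in $L^1$. So the right-hand side tends to zero, a contradiction.
\qed

{\it Proof of Proposition \ref{model}.} We first pass to an extension in which the
small self-joinings are graphs (cf.\ \cite{Ve}). Countably many ergodic systems with
a marked copy can be joined ergodically so that the marked copies coincide. Hence
Lemma \ref{lc} is uniform: there is $\ve_0>0$ such that the balls of radius
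$3\ve_0$ are totally bounded uniformly over all systems and centres. The same then
holds for the set $\cC_k$ of copies reachable from $h$ in at most $k$ steps of length
less than $\ve_0$.

Joining countably many systems again, we choose $Y$ so that, for every $k$ and every
rational $\eta>0$, the largest $\eta$-separated subset of $\cC_k$ is as large as
possible. By completeness $\cC=\bigcup\cC_k$ then gains no new elements in any
ergodic extension. Replace $Y$ by the factor generated by $\cC$. Let $Z$ be the
group of automorphisms of the system $Y$ which preserve $\cC$. It contains the $T_t$
in its centre.

In an ergodic self-joining with $\|h'-h\|<\ve_0$ the two sets $\cC$ coincide. So the
joining is the graph of an element of $Z$. If $\|h\circ z-h\|\le\ve_0/2$, then
$z^{\pm1}$ map each $\cC_k$ isometrically into $\cC_{k+1}$. By the Arzel\`a--Ascoli
theorem these $z$ form a compact set, so $Z$ is locally compact.

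By the Gleason--Yamabe theorem \cite{Tao}, $Z$ has an open subgroup $Z'$ with
arbitrarily small compact normal subgroups $K$ such that $Z'/K$ is a Lie group.
Let $\cG$ be the identity component of $Z'/K$. It acts on the factor of
$K$-invariant sets, and the action can be realised pointwise \cite{Mac}. Average $h$
over $K$ and convolve it with a non-negative smooth bump function on $\cG$. This
gives $\tilde h$ satisfying (a), with $\|\tilde h-h\|<\ve_0/8$ and $\tilde h\neq0$.

The function required is
$\mathbf h=(\tilde h,\tilde h\circ z_1,\dots,\tilde h\circ z_n)$, where $n=\dim\cG$
and the $z_i$ are generic. Indeed, since $\operatorname{Ad}$ is analytic, the
intersection of $n$ generic conjugates of a subspace of $\fg$ is the largest ideal in
that subspace. By Fubini's theorem one choice works for almost all $\om$.

Consider an ergodic self-joining in which $\|\mathbf h'-\mathbf h\|$ is small, and
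lift it to $Y$. Then $\mathbf h'=\mathbf h\circ z$ with $z$ in a compact subset of
$Z$. By compactness $z$ is close to the stabiliser of $\mathbf h$, so
$\mathbf h'=\mathbf h\circ\exp X$ with $X$ small. Finally pass to the factor generated
by the $\cG$-translates of $\mathbf h$, and divide $\cG$ by the kernel of its action.
Then $X\mapsto X\mathbf h$ is injective, which gives the rest of (b) and (c). \qed

From now on $Y,\cG,h$ are as in Proposition \ref{model}, and $\mathsf D(y)$ is the
set of $\om$ at which some translate of $h$ is non-zero. The measures $m_\om$ are
$\cG$-invariant. Fix a Euclidean norm on $\fg$. Let $\pi_\om$ be the orthogonal
projection with kernel $\fn_\om$, and put $|X|_\om=|\pi_\om X|$. Since $\fn_\om$ is
an ideal, $X$ may be replaced by $\pi_\om X$ in $h\circ\exp X$, $Xh$ and $X^2h$,
$m_\om$-almost everywhere. In particular
\begin{equation}\label{lip}
\|h\circ\exp X-h\|_{L^p(m_\om)}\le C|X|_\om\quad(1\le p\le\infty),\qquad
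|Xh|^2\le C|X|_\om^2\,|h| .
\end{equation}
The last inequality holds because the coordinates of $h$ are non-negative and have
bounded second derivatives.

\section{Divergence of nearby orbits}

Let $B_R$ be the ball of radius $R$ in $V$ and let $B=B_1$. A {\it mode} is a
continuous map $P:B\to\fg$ such that, for almost every $\om$, in the sense of
distributions
\begin{equation}\label{mode}
\pi_\om\partial_v^2P=0\ \text{ for }v\perp w(\om),\qquad
\pi_\om\partial_vP=0\ \text{ for }v\perp w(\om),w'(\om).
\end{equation}

\begin{lemma}
The modes are polynomials of bounded degree.
\end{lemma}

{\it Proof.} Consider the symbols $(v\cdot\lambda)^2\varphi$ with $v\perp w(\om)$
and $\varphi\in\fn_\om^\perp$. Let $\om$ run over a set of full measure for which
their span is minimal, so that they annihilate every mode. They generate a submodule
of $\mathbb C[\lambda]\otimes\fg^*$. A vector $\lambda\in\mathbb C^4\setminus\{0\}$
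is proportional to at most one $w(\om)$, so by (b) the values of the symbols at
$\lambda$ span $\fg^*_{\mathbb C}$. By the Nullstellensatz the submodule contains all
homogeneous elements of large degree. \qed

Let $\cU_j$ be the space of modes which are homogeneous of degree $j$, and put
$$
d=\sum_jj\dim\cU_j .
$$
Put $\cF=\Sigma h$ and
$$
d_R(y,y')^2=\avg_{t\in B_R}|\cF(T_ty')-\cF(T_ty)|^2 .
$$
Fix $\kappa>0$. By the ergodic theorem and Egorov's theorem there is a set $Y_0$ of
probability greater than $1-\kappa$ on which the ergodic averages of any prescribed
countable family of integrable functions converge uniformly. We include averages
along $V$ and along $e$ with dilated continuous compactly supported weights, and all
the functions used below together with their squares.

\begin{lemma}\label{lin}
Let $\eta>0$, let $\ve>0$ be small enough and then let $R$ be large enough. If
$y,y'\in Y_0$ and $d_R(y,y')\le\ve$, there is a mode $P$ with
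$$
\avg_{t\in B_R}\bigl|\cF(T_ty')-\cF(T_ty)-\Sigma(P(t/R)h)(T_ty)\bigr|^2\le\eta^2\ve^2 .
$$
\end{lemma}

{\it Proof.} Take sequences $y,y'\in Y_0$ and $R\to\infty$ along which
$d_R(y,y')\to\delta$. We pass to subsequences freely. It suffices to find a mode for
which the left-hand side has limit $o(\delta^2)$, as $\delta\to0$.

{\it Step 1: marks.} Fix a dense sequence $z_1=1,z_2,\dots$ in $\cG$. For
$\om\in\mathsf D(y)$ take the first non-zero profile among those of $|h\circ z_k|$,
and let $-s$ be its least median. We call $s$ the {\it position} of the fibre. The
{\it mark} $a$ consists of $\om$ and the profiles of all the $h\circ z_k$, centred at
this median. Under $T_t$ the mark is unchanged and $s$ increases by $t\cdot w(\om)$.

We get a marked point process of intensity $da\,ds$. Up to a null set, the space of
marks in $\Omega\times L^2(\R)^{\mathbb N}$ is exhausted by compact sets
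$\mathsf A_K$ of finite measure. The space $\mathcal H=L^2(da\,ds)$ consists of ridge
functions $g=g_a(s)$ and contains all the translates of $h$. We write
$U_\tau f=f(\cdot+\tau)$.

{\it Step 2: matching.} Call a point $(a,s)$ of $y$ and a point $(a',s')$ of $y'$
{\it $K$-partners} if $a,a'\in\mathsf A_K$, $|s'-s|\le K$ and $|\alpha|\le K$, where
$\alpha=R(\om'-\om)$. By (\ref{pf}) and equidistribution, only $o(R)$ such pairs with
$|s|=O(R)$ involve a point with two partners.

Give each pair the weight $1/R$ and record $(a,s/R,a',s'-s,\alpha)$. Let
$R\to\infty$ and then $K\to\infty$. The limit has the form
$\nu_{a,\sigma}\,da\,d\sigma$, where $\sigma$ stands for $s/R$ and $\nu_{a,\sigma}$
has mass at most 1. Put $f=U_{s'-s}h_{a'}$, and make $\nu_{a,\sigma}$ a probability
measure by placing the missing mass at $f=0$, $\alpha=0$. Define $p(t)\in\mathcal H$ by
\begin{equation}\label{p}
p(t)_a=\int U_{\alpha\,t\cdot w'(\om)}f\;d\nu_{a,-t\cdot w(\om)} .
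\end{equation}
This is the mean profile of the partner, as seen near the point $Rt\in V$. Each point
of $y'$ is used at most once. So for almost all $(t,\om)$ the integral of $\|f\|^2$
over the marks with direction $\om$ is at most $\|h\|_\om^2$, and
$\|p(t)\|_\om\le\|h\|_\om$.

{\it Step 3: the limiting joinings.} The distribution of $(t,T_{Rt}y,T_{Rt}y')$,
$t\in B$, converges to a family of self-joinings $\lambda_t$ of $Y$. We claim that,
for almost every $t$ and in almost every ergodic component of $\lambda_t$,
\begin{equation}\label{proj}
\text{the orthogonal projection of $h'$ to $\mathcal H$ is }p(t).
\end{equation}
It is enough to compute $\langle h',g\rangle$ for a continuous $g$ supported in
$\mathsf A_{K_0}\times[-K_0,K_0]$, with $h'$ cut off to the same set. Divide
$\Omega$ into intervals $\theta$ of length at most $\beta$ and put
$$
\Gamma(y,y')=\sum_\theta\ \sum_{\om,\om'\in\theta}g(y,\om)h(y',\om').
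$$
By (\ref{pf}) the mean of $\Gamma$ in an ergodic joining is
$\langle h',g\rangle+o(1)$ as $\beta\to0$.

Consider a pair with $|\alpha|>K$. Choose $v\perp w(\om)$ with
$v\cdot w(\om')=3K_0$ and $|v|=O(R/K)$. Translate the subset of $B_R$ on which the
pair contributes to $\Gamma$ by the vectors $jv+3j'K_0e$, $0\le j,j'<K$. This gives
$K^2$ disjoint subsets of $B_{CR}$ on which both positions are $O(K)$. Let $N_\theta$
count the points with mark in $\mathsf A_{K_0}$, direction in $\theta$ and position
$O(K)$. In the limit, all these pairs contribute to the average of $|\Gamma|$ at most
$$
CK^{-2}\sum_\theta\EE N_\theta^2=O(1/K)+o(1)\qquad(\beta\to0).
$$

The other contributing pairs are partners. Sort them into finitely many classes on
which the recorded data are nearly constant. For one class and a bump function $k$,
consider $\sum k(s+Rt\cdot w(\om))$, summed over the points of the class. Let
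$G^\rho(t)$ be its average over the ball of radius $\rho/R$ about $t$. The weak limit
$\bar G$ of $G^\rho$ does not depend on $\rho$.

In $\int_B(G^\rho)^2$, the pairs of points with separated directions contribute at most
$\int_B\bar G^2$ in the limit, by Lemma \ref{det}. The remaining terms are bounded by
those for the whole process on $\mathsf A_{K_0}$. By (\ref{pf}) they give $O(1/\rho)$
as the separation tends to zero. So $G^\rho\to\bar G$ {\it strongly}, as $R\to\infty$
and then $\rho\to\infty$. (This is a form of velocity averaging \cite{GLPS}.)

Summing over the classes, we see that the local averages of $\Gamma$ over large balls
of fixed radius are close in $L^1(B)$ to $\langle p(t),g\rangle$. Under $\lambda_t$
these averages converge to the mean over the ergodic component. This proves (\ref{proj}).

{\it Step 4: $p$ is uniformly close to $h$.} By (\ref{proj}),
$$
\delta^2=\avg_B\,2\langle h-p(t),h\rangle\ge\avg_B\|p(t)-h\|^2 .
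$$
Call $t$ {\it near} if $\|p(t)-h\|$ is below a small constant. For near $t$ we can
apply (c) in almost every component, so that
$$
p(t)=h'=h\circ\exp q(t),\qquad|q(t)|\le C\|p(t)-h\| .
$$
Then $\|p(t)\|=\|h\|$. Equality in Jensen's inequality shows that the integrand in
(\ref{p}) equals $p(t)_a$ almost surely.

If $v\perp w(\om)$, the same measure $\nu$ occurs in (\ref{p}) at $t$, $t+v$ and
$t+2v$. The three integrands have the form $f_0$, $U_\tau f_0$, $U_\tau^2f_0$, where
$\tau=\alpha\,v\cdot w'(\om)$. If $t+v$ and $t+2v$ are near, it follows that
$\|p(t)-p(t+v)\|_\om\le\|p(t+v)-p(t+2v)\|_\om$. By (\ref{lip}),
\begin{equation}\label{ext}
\|p(t)-h\|_\om\le C\bigl(|q(t+v)|+|q(t+2v)|\bigr).
\end{equation}

Cover the closed ball by finitely many open sets $O$, each carrying a random pair
$(\om,v)$ of the following kind. The direction $\om$ is uniform on $\Omega$ minus a
set of arbitrarily small prescribed measure. The vector $v$ is uniform in a small
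ball of $w(\om)^\perp$, and $t+v,t+2v\in B$ for all $t\in O\cap B$. (Near a boundary
point we omit the $\om$ for which $w(\om)$ is almost normal to the sphere, and let $v$
point inwards.) Since $w'$ is not parallel to $w$, the law of $v$ has a density on $V$.

As $\delta\to0$, the points $t+v$ and $t+2v$ are therefore near with high
probability, and the right-hand side of (\ref{ext}) tends to zero in probability,
uniformly in $t$. Since $\|p(t)\|_\om\le C$, we get
$\operatorname{ess\,sup}_B\|p(t)-h\|\to0$. Thus almost every $t$ is near and
$\delta_1=\|q\|_\infty\to0$.

{\it Step 5: linearisation.} We may assume $\delta_1>0$. We have
$p(t)=h+q(t)h+O(\delta_1^2)$ in $L^2(m_\om)$. Fix $\om$ and $v\perp w(\om)$, write
$\Delta_v^2$ for the second difference, and let $g=Xh$ with $|X|\le1$. Integrating
over $\nu$ and over the marks with direction $\om$, we find
$$
|\langle\Delta_v^2p(t),g\rangle_\om|^2\le
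\int\|(1-U_\tau)f_0\|^2\ \int\|(1-U_\tau)g_a\|^2 .
$$
The first factor is $O(\delta_1^2)$, and hence so is $\int\|(1-U_\tau)h_a\|^2$.
Therefore $\tau\to0$ in measure on $\{h_a\ne0\}$. By (\ref{lip}), $g_a=0$ elsewhere,
so the second factor tends to zero. We conclude that
$|\Delta_v^2q(t)|_\om=o(\delta_1)$ for almost every $\om$, uniformly in $t$ and $v$.
If moreover $v\perp w'(\om)$, then $\tau=0$ and $|q(t+v)-q(t)|_\om=o(\delta_1)$.

On each set $O$ we average over $(\om,v)$ and obtain
$$
(\EE\,\pi_\om)\,q(t)=\EE\,\pi_\om\bigl(2q(t+v)-q(t+2v)\bigr)+o(\delta_1).
$$
By (b), $\EE\,\pi_\om$ is invertible if the omitted set is small. The right-hand side
is a convolution with an integrable kernel. So, as $\delta\to0$, the functions
$q/\delta_1$ converge uniformly along subsequences, and the limits are modes of norm 1.
Thus $\|q-P\|_\infty=o(\delta_1)$ for some mode $P$, and $\delta_1=O(\delta)$. The
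limit of the left-hand side in the lemma is
$\avg_B\|p(t)-h-P(t)h\|^2=o(\delta^2)$. \qed

\begin{prop}\label{upper}
For every small $\ve>0$ there are arbitrarily large $R$ such that some subset of
$Y_0$ of probability at least $1-\kappa$ is a union of at most $R^{d+1/4}$ sets of
$d_R$-diameter at most $\ve$.
\end{prop}

{\it Proof.} For a mode $P$ put $[P]_\rho^2=\avg_{B_\rho}\|P(t)h\|^2$. This is the
limit, uniformly on $Y_0$, of the mean square of $\Sigma(P(t/R)h)(T_ty)$ over
$B_{\rho R}$. Fix a large $\rho_0$, and choose $M$ so that $[P]_\rho\le M[P]_1$ for
$1\le\rho\le\rho_0$. We use Lemma \ref{lin} with $\eta$ small compared with
$1/(M\rho_0^2)$.

Let $d_R(y,y')\le\ve$. Suppose that $d_{\rho R}(y,y')=4M\ve$ for some
$\rho\le\rho_0$. The lemma at radius $\rho R$ gives a mode, written in the variable
$t/R$, with $[P]_\rho\ge3M\ve$. Then $[P]_1\ge3\ve$, so $d_R(y,y')\ge2\ve$, which is
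false. By continuity $d_{\rho_0R}(y,y')\le4M\ve$. The lemma now gives a mode with
$[P]_1\le2\ve$ which describes the difference on $B_{\rho_0R}$ with error at most $\ve/4$.

The ball $[P]_1\le2\ve$ is covered by $C\rho_0^d$ sets of $[\,\cdot\,]_{\rho_0}$-diameter
$\ve/4$, with $C$ independent of $\rho_0$. So for $R\ge R_0$, any subset of $Y_0$ of
$d_R$-diameter $\ve$ splits into $C\rho_0^d\le\rho_0^{d+1/5}$ sets of
$d_{\rho_0R}$-diameter $\ve$. By separability, finitely many sets suffice at radius
$R_0$. It remains to iterate. \qed

\section{Thin sets of directions and transcendence}

We now contradict Proposition \ref{upper}. The idea is to apply a long sequence of
random symmetries, each of which is visible on a certain set of directions and almost
trivial on the thinner sets used before it. The symmetries can then be read back one
after another from the final pattern, and they carry too much information.

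We choose in turn a small $\kappa$, a large integer $b$, a small $\ve_1$, a small
$\ve$ and a large $R$. The constants $c$, $C$ and $O(1)$ may depend on $\kappa$, but
not on the later choices.

First we construct subspaces $\fg=\fg_0\supset\fg_1\supset\dots\supset\fg_I=0$ and
sets $\Omega_1,\dots,\Omega_I$ of positive measure. By (b), the $\om$ with
$\fg_{i-1}\not\subset\fn_\om$ form a set of positive measure. Take a subspace
$\fg_i\subset\fg_{i-1}$ of maximal dimension which lies in $\fn_\om$ on a subset
$\Omega_i$ of positive measure of that set. By maximality, each
$X\in\fg_{i-1}\setminus\fg_i$ has $|X|_\om>0$ almost everywhere on $\Omega_i$. Hence
for $S\subset\Omega_i$ of positive measure
$$
\|X\|_S=\sup_{\om\in S}|X|_\om
$$
is a norm on $\fg_{i-1}/\fg_i$. For a norm $N$ on this space put
$\ell(N)=-\log\operatorname{vol}\{N\le1\}$, and write $\ell(S)=\ell(\|\cdot\|_S)$.

By algebraic independence, the functions $\Pi\circ w$, with $\Pi$ a homogeneous
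polynomial of degree $j$, form a space of dimension $D_j=\binom{j+3}3$ on every
interval. Its Wronskian has finitely many zeros. Shrinking $\Omega_i$, we may assume
that it lies in a short closed interval free of these zeros for all $j$ with
$\cU_j\ne0$, and that (\ref{mode}) holds at all its points. Since $Xh=0$ wherever
$h=0$, we may also assume that
\begin{equation}\label{nondeg}
\int|h|\,|Xh|\,dm_\om\ge c|X|_\om\qquad(\om\in\Omega_i,\ X\in\fg).
\end{equation}

Let $n_{ij}$ be the dimension of the space of modes in $\cU_j$ with values in
$\fg_{i-1}$, taken modulo those with values in $\fg_i$. Put $d_i=\sum_jjn_{ij}$ for
$i>1$ and $d_1=1+\sum_jjn_{1j}$. Then $\sum d_i=d+1$.

\begin{lemma}\label{cells}
Let $S_0\subset\Omega_i$ with $|S_0|\ge|\Omega_i|/2$. There are sets
$S_l\supset S_l'\supset S_l''\supset S_{l+1}$, $l\ge0$, such that
\begin{enumerate}
\item[(i)] $|S_l|\ge c(64b)^{-l}$ and $|S_l'|\ge|S_l|/2$;
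\item[(ii)] every $X$ satisfies $|X|_\om\ge c\|X\|_{S_l'}$ on a proportion $c$ of
$S_l$, and $|X|_\om\ge c\|X\|_{S_l''}$ on a proportion $c$ of $S_l'$;
\item[(iii)] $\ell(S_l'')-\ell(S_{l+1})\ge d_i\log b-O(1)$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $n=\dim\fg_{i-1}/\fg_i$. The vectors $X$ such that $|X|_\om>1$ on
less than $1/2n$ of $S_l$ form a bounded neighbourhood of zero. Choose $n$ of them
with nearly maximal determinant. All the others are combinations of these with
coefficients at most 2. Removing the $n$ exceptional sets gives $S_l'$, and
(ii) follows by homogeneity. The same operation applied to $S_l'$ gives $S_l''$.

Let $J$ be an interval maximising $|S_l''\cap J|^2/|J|$. Put $\delta=|J|$ and
$S=S_l''\cap J$. An interval of length $\eta\delta$ then contains at most a proportion
$\sqrt\eta$ of $S$.

By (\ref{mode}), a mode $P\in\cU_j$ with $j\ge1$ has the form
$$
\pi_\om P(t)=(t\cdot w)^jA_\om+j(t\cdot w)^{j-1}(t\cdot w')B_\om .
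$$
So for a homogeneous polynomial $\Pi$ of degree $j$ the element
$\Pi(\partial)P\in\fg$ satisfies
\begin{equation}\label{jet}
\pi_\om\,\Pi(\partial)P=j!\,\bigl((\Pi\circ w)(\om)A_\om+(\Pi\circ w)'(\om)B_\om\bigr).
\end{equation}
Put $|P|_\om=|A_\om|+|B_\om|/\delta$. Choose $O(1)$ points $\om_k\in S$ such that
$\sup_S|P|_\om\le2\max_k|P|_{\om_k}$ for all these modes. Divide $J$ into $b$ equal
intervals. One of them, $J'$, is at distance at least $c\delta$ from all the $\om_k$
and contains at least $1/2b$ of $S$. Put $S_{l+1}=S\cap J'$. The maximum over
intervals $J$ of $|S_l\cap J|^2/|J|$ decreases at most by the factor $64b$ at each
step. It is at most $|S_l|$, which proves (i).

Take $\om_0\in J'$. As the Wronskian does not vanish, there are $\Pi_1,\Pi_2$ of
degree $j$ with
$$
\Pi_\iota\circ w=x^{D_j-\iota}\bigl(1+O(\om-\om_0)\bigr),\qquad
x=(\om-\om_0)/\delta,\quad\iota=1,2,
$$
and this relation can be differentiated. Put $X_\iota=\Pi_\iota(\partial)P$. At the
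points $\om_k$ we have $c\le|x|\le1$, so the two equations (\ref{jet}) determine
$A_\om$ and $B_\om/\delta$ with bounded coefficients. On $J'$ we have $|x|\le1/b$.
Hence, for $P$ with values in $\fg_{i-1}$,
$$
\|X_1\|_{S_l''}+\|X_2\|_{S_l''}\ge c\sup_S|P|_\om
\ge c\,b^{D_j-3}\bigl(b\|X_1\|_{S_{l+1}}+\|X_2\|_{S_{l+1}}\bigr).
$$

Replace the two norms by comparable Euclidean ones. Let $\mathcal N(k)$ be the number
of singular values of $\|\cdot\|_{S_l''}$ relative to $\|\cdot\|_{S_{l+1}}$ which are
at least $cb^k$. The pairs $(X_1,X_2)$ form a space of dimension $n_{ij}$, so the
min-max principle gives
$$
\mathcal N(D_j-2)+\mathcal N(D_j-3)\ge n_{ij}.
$$
For $j=1$ this says $\mathcal N(1)+\mathcal N(2)\ge n_{i1}$. For $j\ge2$ it gives
$\mathcal N(k)\ge n_{ij}/2$ whenever $D_{j-1}\le k\le D_j-3$, and the number of such
$k$ is
\begin{equation}\label{room}
\binom{j+2}2-2\ \ge\ 2j .
\end{equation}

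The value $k=3$ has not been used yet. The homomorphism $V\to\fg$ is a mode with
$A_\om=\pi_\om e$ and $B_\om=0$. On $\Omega_1$ we have $\pi_\om e\ne0$, because a
non-zero integrable profile is not constant. For this mode (\ref{jet}) gives
$\|X_1\|_{S_l''}\ge cb^3\|X_1\|_{S_{l+1}}$, so $\mathcal N(3)\ge1$ when $i=1$.
Summing over a bounded range of $k\geq1$ we get $\sum\mathcal N(k)\ge d_i$, which
implies (iii). \qed

{\it Proof of Theorem \ref{rigid}.} Take $R$ and a partition as in Proposition
\ref{upper}. Let $k(y)$ be the label of the set containing $y$, with $k(y)=0$ if there
is none.

{\it Step 1: the label predicts the profiles.} For $0\le\sigma\le R/2$ put
$$
\hat h_y(\om,\sigma)=\avg\{\cF(T_{\sigma e+v}y):\ v\perp w(\om),\ |v|\le R/2\}.
$$
By (\ref{pf}), the conditional expectation of $\cF$ on the ridge functions is $h$.
By the mean ergodic theorem for $w(\om)^\perp$, we have $\hat h_y(\om,0)\to h(y,\om)$
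in $L^1(|h|\,dm)$. Choose a point $y_k$ in each set of the partition, write
$\hat h_k=\hat h_{y_k}$ and put $\hat h_0=0$. For $S\subset\Omega$ define
$$
\langle g\rangle_S(y)=\frac2{R|S|}\sum_{\om\in S}\int_0^{R/2}g(T_\sigma y,\om)\,d\sigma,
\qquad
\Delta_S(y,k)=\bigl\langle\,|h|\min(1,|h-\hat h_k|)\bigr\rangle_S(y),
$$
where $\hat h_k$ is evaluated at $(\om,\sigma)$. If $k(y)=k\ne0$, then
$$
\langle|h|\,|\hat h_y-\hat h_k|\rangle_\Omega(y)\le
C\avg_{B_R}\Bigl(\sum_\om|h(T_ty,\om)|\Bigr)|\cF(T_ty)-\cF(T_ty_k)|\le C\ve .
$$
So the measure $S\mapsto|S|\,\EE[1_{k(y)\ne0}\Delta_S(y,k(y))]$ has total mass at most
$C\ve+o(1)$. Let $S_0\subset\Omega_i$ be the set where its density is at most $\ve_1$.
Then $|S_0|\ge|\Omega_i|/2$ and
\begin{equation}\label{pred}
\EE\bigl[1_{k(y)\ne0}\,\Delta_S(y,k(y))\bigr]\le\ve_1\qquad(S\subset S_0).
\end{equation}

For each $i$ apply Lemma \ref{cells}, up to
$L=\lfloor(1-\kappa)\log R/\log(64b)\rfloor$. For an admissible $g$, Lemma \ref{pair} gives
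\begin{equation}\label{lln}
\operatorname{Var}\langle g\rangle_S\le C/(R|S|),
\end{equation}
and this is $O(R^{-\kappa})$ for all the sets used below.

{\it Step 2: the digits.} Define norms by $N_L=\|\cdot\|_{S_L}$ and
$N_l=\max(\|\cdot\|_{S_l},2N_{l+1})$. For every $i$ and $l<L$ we shall choose an
independent random {\it digit} $\exp X$, with $X\in\fg_{i-1}$ and
$N_{l+1}(X)\le\ve_1$. Starting from a random point of $Y$, we apply first the digits
with $i=1$ in the order $l=L-1,\dots,0$, then those with $i=2$, and so on. Every
intermediate point has the invariant distribution. Let $k$ be the label of the final
point.

Fix $(i,l)$, and let $y$ and $y_+$ be the points just before and just after this
digit. For $\om\in S_l$, the sum of $|X|_\om$ over all later digits is at most
$2\ve_1$. So by (\ref{lip}), (\ref{pred}) and Markov's inequality, for any given
$S\subset S_l$,
\begin{equation}\label{test}
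\Delta_S(y_+,k)\le C\ve_1\quad\text{with probability at least }1-2\kappa .
\end{equation}
We shall construct from $y$ and $k$ a list of candidates for the digit. The list will
have prior probability at most $e^{-G_l}$ and will contain the true digit with
probability at least $1-4\kappa$. Let $c_1$ be a small constant. There are two cases.

{\it Case 1: $N_{l+1}(X)\le\ve_1$ implies $\|X\|_{S_l'}\le c_1$.} Put
$N_l''=\max(\|\cdot\|_{S_l''},N_{l+1})$, and let $M>2$ be a large constant. Choose $X$
uniformly from a maximal subset of $\{N_{l+1}\le\ve_1\}$ which is $M\ve_1$-separated
for $N_l''$. This set is then separated for $\|\cdot\|_{S_l''}$. Its cardinality
$e^{G_l}$ is bounded in terms of $\ve_1$, and by comparing volumes
$$
G_l\ge\ell(N_l'')-\ell(N_{l+1})-O(1).
$$
List the candidates which pass the test (\ref{test}) with $S=S_l'$. For two different
candidates $X_1,X_2$ put $h_\iota=h\circ\exp X_\iota$ and
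$$
g=\min(|h_1|,|h_2|)\,\min(1,|h_1-h_2|).
$$
If both pass, then $\langle g\rangle_S(y)\le2C\ve_1$. On the other hand, for
$\om\in S$ we have $h_1-h_2=(X_1-X_2)h+O(c_1|X_1-X_2|_\om)$ in
$L^1(m_\om)\cap L^\infty(m_\om)$. So (\ref{nondeg}) gives
$\int g\,dm_\om\ge c|X_1-X_2|_\om$, and by (ii) the mean of $\langle g\rangle_S$ is
at least $cM\ve_1$. By (\ref{lln}), with probability $1-o(1)$ at most one candidate
passes. Otherwise we declare the list empty.

{\it Case 2: some $X$ has $N_{l+1}(X)\le\ve_1$ and $\|X\|_{S_l'}>c_1$.} By (ii),
$|X|_\om\ge c$ on a set $S\subset S_l$ with $|S|\ge c|S_l|$. The digit is
$\exp\tau X$, with $\tau$ uniform in $[0,1]$. On $S$ the functions $g_1=Xh/|X|_\om$
and $g_2=X^2h/|X|_\om^2$ are uniformly admissible, and $\|g_1\|_\om^2\ge2c_2>0$ by
(\ref{nondeg}). List the $\tau$ for which $(\exp\tau X)y$ passes (\ref{test}) and has
$\langle|g_1|^2\rangle_S\ge c_2$. By (\ref{lln}) the true digit meets the second
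condition with probability $1-o(1)$.

Let $\phi$ be a smooth non-decreasing function with $\phi'=1$ on $[-M\ve_1,M\ve_1]$
and $|\phi|\le2M\ve_1$. Put $\Theta=\sum\phi'(h-\hat h_k)\,g_1^2$, where the sum is
over the coordinates. We have $|g_1|^2\le C|h|$ by (\ref{lip}). So for large $M$,
$\langle\Theta\rangle_S\ge c_2/2$ at every listed $\tau$. Along the flow of $X$,
integration by parts gives
$$
\int_0^1\Theta\,d\tau=\frac1{|X|_\om}\Bigl[\sum\phi(h-\hat h_k)g_1\Bigr]_0^1
-\int_0^1\sum\phi(h-\hat h_k)g_2\,d\tau .
$$
Thus the measure of the list is at most $\ve_1$ times a function of $y$ with bounded
expectation. With probability $1-\kappa$ it is at most $C\ve_1$; otherwise we declare
the list empty. In this case $G_l=\log(1/\ve_1)-O(1)$.

{\it Step 3: adding up.} For norms $N'\le N''$ and any norm $N$, the min-max
principle gives
$$
\ell(\max(N'',N))-\ell(N'')\le\ell(\max(N',N))-\ell(N')+O(1).
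$$
Put $u_l=\ell(N_l)-\ell(S_l)$, so that $u_l\ge0$ and $u_L=0$. Apply the inequality
with $N=N_{l+1}$ and $N''=\|\cdot\|_{S_l}$, taking for $N'$ the norm of $S_{l+1}$ or
of $S_l''$. We get
$$
u_l\le u_{l+1}+O(1),\qquad u_l\le\ell(N_l'')-\ell(S_l'')+O(1).
$$
Take $\ve_1\le b^{-d-1}$. The second inequality and (iii) in Case 1, and the first
inequality in Case 2, show that
$$
G_l\ge d_i\log b+u_l-u_{l+1}-O(1).
$$

By Fano's inequality for lists, the mutual information between a digit and $k$, given
the initial point and the earlier digits, is at least $(1-4\kappa)G_l-\log2$. By the
chain rule, the sum over all the digits is at most the entropy of $k$. Therefore
$$
\log(R^{d+1/4}+1)\ge(1-4\kappa)\,L\,\bigl((d+1)\log b-O(1)\bigr).
$$
For small $\kappa$ and large $b$ the right-hand side exceeds $(d+\frac12)\log R$. This
contradiction proves the theorem. \qed

\section{Spectral statistics}

We return to the notation of section 2 and prove Theorem \ref{main}. The map from the
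parameters to $(c,\beta,\beta_1,\beta_2)$ is a submersion, so we may work with the latter.

Put $x=n/\Lambda$ and consider energies $e\Lambda$. After division by $\Lambda$,
(\ref{ode}) is a semiclassical operator with Planck constant $\Lambda^{-1/2}$ and a
single-well potential. The magnetic term is of lower order. Put
$$
I(x,e)=\frac1\pi\int\bigl(e-\beta x-c|x|\cosh2\mu z\bigr)_+^{1/2}dz .
$$
We use three standard consequences of the WKB approximation with two simple turning
points \cite{Ol}. They hold locally uniformly in the parameters and in the region
$x\ne0$, $e>\beta x+c|x|$.
\begin{enumerate}
\item The number of eigenvalues of (\ref{ode}) below $e\Lambda$ is
$\sqrt\Lambda\,(I(x,e)+o(1))$.
\item Consecutive eigenvalues near $e\Lambda$ are at distance $\asymp\sqrt\Lambda$.
\item The expectations of $\cosh2\mu z$ and $e^{\mu z}$ in the eigenfunctions tend to
their time averages $\langle\cdot\rangle$ over the classical orbit.
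\end{enumerate}

For all $n\ne0$, Sturm's comparison theorem bounds the number of eigenvalues below
$e\Lambda$ by $O(\sqrt\Lambda\log(2+\Lambda/|n|))$, and there are none unless
$n=O(\Lambda)$. So by (\ref{bern}) the small values of $|x|$ contribute negligibly.
Put $\delta=\sqrt{\log\Lambda/\Lambda}$. By (1) and (\ref{bern}), for each $\epsilon$,
\begin{equation}\label{dens}
\frac\delta\Lambda\sum_{n,k}\operatorname{Dirac}_{(n/\Lambda,\ \cE_{n,\epsilon,k}/\Lambda)}
\longrightarrow\rho\,dx\,de,\qquad \rho=\kappa_{\sgn x}\,\partial_eI .
\end{equation}
Integrating first in $x$ and using
$\int dz/(\cosh2\mu z+\cos\theta)=\theta/(\mu\sin\theta)$, we obtain (\ref{weyl}).

Now let $\tau=(e,c,\beta,\beta_1,\beta_2)$ be random, with a smooth compactly
supported density. Let $\xi_\Lambda$ be the point process formed by the points
$$
(\om,s)=\bigl((n/\Lambda,\epsilon),\ (\cE_{n,\epsilon,k}-e\Lambda)/\delta\bigr).
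$$
Integration over $e$ and (\ref{dens}) show that, jointly with $\tau$, its intensity
tends to $\rho\,dx\,ds$, with no loss of mass at the ends of the ranges of $x$. Let
$(\tau,\xi)$ be any limit in law of $(\tau,\xi_\Lambda)$.

\begin{prop}\label{ann}
Conditionally on $\tau$, the process $\xi$ is Poisson with intensity $\rho\,dx\,ds$.
\end{prop}

{\it Proof.} We localise $\tau$ and restrict $x$ to compact subintervals of the
allowed region, one for each choice of $\sgn x$ and $\epsilon$. There $\rho$ is
analytic and positive, so an analytic change of variable makes the intensity Lebesgue.
We verify the hypotheses of Theorem \ref{rigid}.

{\it Second moments.} For fixed $c,\beta_1,\beta_2$, each level is a straight line of
slope $x$ in the $(\beta,e)$-plane. For two levels, the map $(\beta,e)\mapsto(s,s')$
has Jacobian $(\Lambda/\delta)^2|x-x'|$. So for $|x-x'|\ge\eta$ the expected number of
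pairs is a double Riemann sum for (\ref{dens}), with weight $|x-x'|^{-1}$. In the
limit, change variables from the two intercepts to the crossing point $(\beta,e)$. The
weight cancels, and we get the density $\rho(x)\rho(x')$.

Next take one of the $O(\Lambda/\delta)$ levels, and take $n'$ with
$0<|n-n'|\le\eta\Lambda$. By (2), there are $O(1+|n-n'|/\sqrt\Lambda)$ levels with this
$n'$ which meet the first one within the support of the density. Each pair lies in a
bounded $s$-window with probability $O(\delta^2/(\Lambda|n-n'|))$. By (\ref{bern}) the
total contribution is
$$
O\Bigl(\delta\sum_{n'}\bigl(|n-n'|^{-1}+\Lambda^{-1/2}\bigr)\Bigr)
=O(\delta\log\Lambda+\eta)+o(1).
$$

If $n'=n$, then by (2) we must have $\epsilon'=-\epsilon$, and there are $O(1)$ choices
of $k'$. The Hellmann--Feynman formula and (3) give
\begin{equation}\label{hf}
\partial_\beta\cE=\Lambda x,\qquad
\partial_c\cE\sim\Lambda|x|\langle\cosh2\mu z\rangle,\qquad
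\partial_{\beta_1}\cE\sim\epsilon a\sqrt{\Lambda|x|}\,\langle e^{\mu z}\rangle .
\end{equation}
As $\beta_1$ varies, the two levels therefore move in opposite directions with speed
$\asymp a\sqrt\Lambda$. Such pairs contribute $O(\delta/(a\sqrt\Lambda))=o(1)$.

All this remains true with an additional smooth weight in $\tau$. Hence (\ref{mom})
holds conditionally on almost every $\tau$.

{\it Shear invariance.} For $t=(t_0,\dots,t_3)$, change $e,\beta,c,\beta_1$ by
$$
-t_0\delta/\Lambda,\qquad t_1\delta/\Lambda,\qquad t_2\delta/\Lambda,\qquad
t_3\delta/(a\sqrt\Lambda)
$$
respectively. These increments tend to zero, so the law of $\tau$ changes by $o(1)$ in
total variation. By (\ref{hf}) each $s$ changes by $t\cdot w(\om)+o(1)$, where
$$
w=\bigl(1,\ x,\ |x|\langle\cosh2\mu z\rangle,\ \epsilon\sqrt{|x|}\,\langle e^{\mu z}\rangle\bigr).
$$
So for almost every $\tau$ the conditional law of $\xi$ is shear-invariant. The map $w$
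is analytic and injective, and $w'\ne0$.

{\it Transcendence.} Put $m=(e-\beta x-c|x|)/(2c|x|)$, which is a non-constant
fractional linear function of $x$ on each interval. Substitute
$\sinh\mu z=\sqrt m\sin\varphi$. The time measure on the orbit becomes proportional to
$d\varphi/\sqrt{1+m\sin^2\varphi}$, so that
$$
\langle\cosh2\mu z\rangle=\frac{2\mathbf E}{\mathbf K}-1,\qquad
\langle e^{\mu z}\rangle=\frac\pi{2\mathbf K},
$$
where
$$
\mathbf K=\int_0^{\pi/2}\frac{d\varphi}{\sqrt{1+m\sin^2\varphi}},\qquad
\mathbf E=\int_0^{\pi/2}\sqrt{1+m\sin^2\varphi}\,d\varphi .
$$
It is classical that $m,\mathbf K,\mathbf E$ are algebraically independent. Indeed,
$(\mathbf K,\mathbf E)$ solves Legendre's linear system, whose monodromy group is
Zariski dense in $SL_2(\mathbb C)$. By analytic continuation an algebraic relation
would hold for every solution, and so it would be trivial. Thus $w_1,w_2,w_3$ are
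algebraically independent, and Theorem \ref{rigid} applies. \qed

{\it Proof of Theorem \ref{main}.} Forget the marks $\om$. By Proposition \ref{ann}, the
points $\bar N(\cE_{n,\epsilon,k})-\bar N(e\Lambda)$ converge in law to a Poisson process
of intensity 1. Their counts in bounded intervals have convergent means, and so are
uniformly integrable.

Let $W_M$ be the number of these points in $[0,M]$ whose next $r$ spacings are at most
$s_1,\dots,s_r$. By the law of large numbers for the Poisson process,
$$
\lim_{M\to\infty}\ \limsup_{\Lambda\to\infty}\
\EE\,\Bigl|\frac{W_M}M-\prod_{i=1}^r(1-e^{-s_i})\Bigr|=0 .
$$
For fixed parameters, integrate $W_M/M$ against $d\bar N(e\Lambda)$ over
$\eta\le e\le1$. By (\ref{dens}), the result is the number of levels in
$[\eta\Lambda,\Lambda]$ with the given property, up to $o(\bar N(\Lambda))$. The levels
below $\eta\Lambda$ form a proportion $O(\eta^{3/2})$. This proves the required
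convergence for the sequence of levels, in $L^1$ over the parameters.

Taking $r=1$ and $s_1\to0$, we see that in measure only $o(\bar N(\Lambda))$ levels
coincide with another one. Deleting the repetitions and adding the $O(\sqrt\Lambda)$
eigenvalues $4\pi^2k^2$ does not change the limit. \qed

\section{Concluding remarks}

For the operators (\ref{H}) the failure of the Berry--Tabor prediction is entirely due
to the multiplicities found in \cite{BDV}. The only arithmetic fact we have used is the
density (\ref{bern}), and nothing was needed about the gaps between the values of $Q$.

Two questions remain open. The first concerns the field-free Laplacian, for which the
energy and the metric supply only three shears. The dimensions $D_j$ then grow only
quadratically, and the count in Lemma \ref{cells}, in particular (\ref{room}), fails.
The analogue of Theorem \ref{rigid} for a transcendental curve $(1,w_1,w_2)$ would
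settle this case by the argument of section 7. With two shears the analogue is false, as
a random affine lattice shows.

The second concerns the mode of convergence. Theorem \ref{main} gives convergence for
almost all parameters along a sequence $\Lambda\to\infty$. The proof provides no rate,
and so does not give almost everywhere convergence along all $\Lambda$.

\end{document}
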